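\documentclass{amsart}
\usepackage{amssymb,amsmath,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\RCD}{\mathrm{RCD}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Scal}{Scal}

\begin{document}
\title{Ricci flows from almost Euclidean RCD spaces in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Ricci flows from spaces with a synthetic lower Ricci bound, in every dimension $n\ge3$ and without assuming that the space is a limit of smooth manifolds. If a small ball in a noncollapsed $\RCD(K,n)$ space has almost Euclidean volume, then a smaller ball is the initial datum of a Ricci flow with $|Rm|\le\alpha/t$ on a uniform time interval. The flow can be chosen to inherit any lower scalar curvature bound that holds almost everywhere. There are two applications. A compact noncollapsed RCD space whose volume densities are close to $1$ is the initial datum of a Ricci flow on a closed manifold. If its scalar curvature is nonnegative almost everywhere, then it is either homeomorphic to a manifold of positive scalar curvature or isometric to a smooth Ricci-flat manifold.
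\end{abstract}
\maketitle

\section{Introduction}

Hamilton's Ricci flow \cite{H1} is the equation
$$\partial_tg(t)=-2Rc(g(t)).$$
A solution $(M,g(t))$, $t\in(0,T]$, \emph{starts from} a metric space $(X,d)$ if there is a homeomorphism $\iota:X\to M$ such that $d_{g(t)}(\iota x,\iota x')\to d(x,x')$ uniformly as $t\to0$. The construction of flows from Alexandrov spaces and RCD spaces is among the open problems in Simon's survey \cite{S2}.

For closed surfaces the problem is solved by the work of Richard \cite{R} and Lytchak--Stadler \cite{LS}. In higher dimensions, the existence theorems in the literature need smooth data from the outset. One may assume that $X$ is a limit of manifolds with a curvature bound that the flow almost preserves \cite{ST,BCW,Lai}. One may also assume that $d$ comes from a metric tensor uniformly close to a smooth one \cite{S1}, as happens under two-sided curvature bounds \cite{CMZ}. The recent uniqueness theorems \cite{F,FLS} concern flows with a lower sectional curvature bound, whose initial spaces are again limits of such manifolds. The definition of an RCD space provides no smooth approximation. Moreover, for $n\ge4$ the flow does not preserve nonnegative Ricci curvature \cite{Ma}.

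Our starting point is a theorem of Cheng, which builds on the pseudolocality theorems of Perelman \cite{P} and Wang \cite{W}. It needs neither completeness nor a Ricci bound.

\begin{thm}[Cheng, Theorems 1.3 and 1.4 in \cite{C}]\label{cheng}
Given $\alpha\in(0,1)$ and $n\ge2$, there are $\delta_0,\epsilon_0>0$ such that the following holds. Let $B_{g_0}(x_0,r_0)$ be relatively compact in a smooth manifold $(M^n,g_0)$. Assume that $R\ge-r_0^{-2}$ on this ball and that every regular domain $\Omega$ in it satisfies
$$\Area(\partial\Omega)^n\ge(1-\delta_0)n^n\omega_n\Vol(\Omega)^{n-1}.$$
Then a Ricci flow with $g(0)=g_0$ exists on $B_{g_0}(x_0,r_0/2)\times[0,(\epsilon_0r_0)^2]$, with
\begin{equation}\label{bounds}
|Rm|\le\frac\alpha t,\qquad \Vol B_{g(t)}(x,\sqrt t)\ge(1-\alpha)\omega_nt^{n/2}.
\end{equation}
If $g_0$ is complete and the assumptions hold at every $x_0$, such a flow exists on all of $M$.
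\end{thm}

It is natural to try to approximate an RCD space by metrics to which Theorem \ref{cheng} applies. Some restriction on the singularities is necessary. The spherical suspension of $\R P^{n-1}$, $n\ge3$, is not a manifold. It is also not enough to assume that $X$ is a topological manifold, since there are Alexandrov metrics on nonsmoothable manifolds \cite{GQ}. We shall assume that volumes are almost Euclidean. This still allows a dense set of conical singularities.

Direct mollification does not give the approximation. In harmonic coordinates, a cone of angle $2\pi(1-\beta)$ has the metric $|z|^{-2\beta}|dz|^2$, which is not comparable to a smooth tensor. Mollifying at scale $r$ produces nonlinear curvature errors of order $\beta^2r^{-2}$ on a set of area $r^2$, and these do not tend to zero even in $L^1$. Our main task is to show that such errors are always dominated by positive curvature at the same or larger scales.

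To state the results, let $(X,d,\m)$ be a noncollapsed $\RCD(K,n)$ space, so that $\m=\mathcal H^n$. This class includes the $n$-dimensional Alexandrov spaces with curvature bounded below \cite{Pe,ZZ}. A \emph{test function} is a bounded Lipschitz function in the domain of $\Delta$ whose Laplacian lies in $W^{1,2}$. For an $n$-tuple $v$ of test functions put $G_v^{ij}=\langle\nabla v^i,\nabla v^j\rangle$. Gigli's Ricci tensor \cite{G} is the matrix-valued measure
\begin{equation}\label{ric}
\mathbf{Rc}_v^{ij}=\tfrac12\Delta G_v^{ij}-\big(\sym\langle\nabla\Delta v^i,\nabla v^j\rangle+\langle\nabla^2v^i,\nabla^2v^j\rangle\big)\m ,
\end{equation}
and it satisfies $\mathbf{Rc}_v\ge KG_v\m$. We write $\Scal\ge\sigma$ on an open set if, for every $v$,
$$\tr\Big(G_v^{-1}\frac{d\mathbf{Rc}_v}{d\m}\Big)\ge\sigma$$
at almost every point of that set where $\det G_v>0$. This always holds with $\sigma=nK$, but $\sigma$ may be positive while $K$ is very negative. If $X$ is smooth outside a closed null set, the condition says that $R\ge\sigma$ on the smooth part.

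\begin{thm}\label{local}
Given $\alpha\in(0,1)$ and $n\ge3$, there are $\delta,\rho,T>0$ such that the following holds. Let $X$ be a noncollapsed $\RCD(-\delta,n)$ space with
$$\m(B_1(p))\ge(1-\delta)\omega_n,$$
and let $\Scal\ge\sigma$ on $B_1(p)$. Then there are a smooth, possibly incomplete, Ricci flow $(M^n,g(t))$, $t\in(0,T]$, and an open topological embedding $\iota:B_\rho(p)\to M$ such that \eqref{bounds} holds on the image of $\iota$,
$$d_{g(t)}(\iota x,\iota x')\to d(x,x')\quad\text{uniformly as }t\to0,$$
and $\liminf_{t\to0}\inf_MR(g(t))\ge\sigma$.
\end{thm}

After rescaling, Theorem \ref{local} applies near almost every point of every noncollapsed RCD space. The first application is a global version. Write $\vartheta(x)=\lim_{r\to0}\m(B_r(x))/(\omega_nr^n)$ for the volume density.

\begin{thm}\label{global}
Given $\alpha\in(0,1)$ and $n\ge3$, there is $\delta>0$ such that the following holds. Let $X$ be a compact noncollapsed $\RCD(K,n)$ space, for any $K\in\R$, with $\vartheta\ge1-\delta$ and $\Scal\ge\sigma$. Then a Ricci flow on a closed smooth manifold starts from $X$ and satisfies \eqref{bounds} and $R(g(t))\ge\sigma$.
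\end{thm}

The second application extends the classical rigidity theorems for scalar curvature to these spaces.

\begin{thm}\label{rigidity}
For $n\ge3$ there is $\delta(n)>0$ such that the following holds. Let $X$ be a compact noncollapsed $\RCD(K,n)$ space with $\vartheta\ge1-\delta$ and $\Scal\ge0$. Then $X$ is homeomorphic to a closed manifold of positive scalar curvature or isometric to a smooth Ricci-flat manifold. In particular:
\begin{enumerate}
\item if $X$ is homeomorphic to a torus, it is a flat torus;
\item if $X$ is homeomorphic to a spin manifold with $\hat A\ne0$, for instance a K3 surface, then $X$ is smooth and Ricci-flat;
\item no nonnegatively curved Alexandrov space with $\vartheta\ge1-\delta$ is homeomorphic to a closed spin manifold with $\hat A\neq0$.
\end{enumerate}
\end{thm}

Rigidity of this kind is known for various classes of rough metric tensors on a smooth manifold; see \cite{LLS} and its references. Here no tensor is given, and nothing is assumed about the structure of the singular set. We do not treat spaces with small densities, and we claim neither uniqueness nor a lower Ricci bound for the flow.

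Cheng's work enters through his existence theorem. Our approximations are in general incomplete and have no uniform Ricci bound, so we need Theorem \ref{cheng} to flow them. Their construction loosely resembles his proof, with one conformal correction at each of a geometric sequence of scales and with losses whose sum is controlled. Mollification followed by a conformal correction goes back to Miao \cite{Mi}, and the renormalized coordinates come from Cheeger--Jiang--Naber \cite{CJN}. The new ingredients are the superlinear error estimates and their absorption across scales.

Section 2 collects known results and sets up coordinates. Section 3 constructs the approximating metrics. Theorem \ref{local} is proved in Section 4, and Theorems \ref{global} and \ref{rigidity} in Section 5.

\section{Preliminaries}

The letters $C,c$ denote positive dimensional constants, and further dependence is shown by a subscript. The symbol $\Psi$ denotes a quantity that tends to $0$ as $\delta\to0$, uniformly in the space, when the other parameters are fixed. We use the Bishop--Gromov inequality, the local Sobolev and Poincar\'e inequalities, the Sobolev-to-Lipschitz property, and the following facts about noncollapsed RCD spaces.
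\begin{itemize}
\item[(F1)] A ball of almost Euclidean volume with almost nonnegative Ricci curvature is Gromov--Hausdorff (GH) close to a Euclidean ball \cite{DG}. A smaller ball is a topological manifold \cite{KM} and has a harmonic GH approximation to $\R^n$ \cite{BNS}.
\item[(F2)] Bounds for $\|f\|_{L^1}$ and $\|\Delta f\|_{L^\infty}$ on a ball give interior Lipschitz bounds \cite{J}. Along a convergent sequence of spaces, such functions subconverge locally uniformly and strongly in $W^{1,2}_{loc}$, and their Laplacians converge weakly \cite{AH}.
\item[(F3)] An injective Lipschitz map $v$ to $\R^n$ pushes $J\m$ forward to Lebesgue measure on its image, where $J=(\det G_v)^{1/2}$. This is the area formula \cite{K} on the rectifiable space $X$ \cite{MN,DG}.
\item[(F4)] At almost every $x$ the tangent cone is $\R^n$, and the blow-ups of a given Lipschitz function $f$ are linear with slope $|\nabla f|(x)$ \cite{Ch,DG}.
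\end{itemize}
We also call a function a test function if it agrees with one near each point of its domain.

\begin{thm}[\cite{Sa,G}]\label{calculus}
Let $v$ be a tuple of test functions and let $\Phi$ be smooth. Then $\nabla^2v\in L^2_{loc}$, $|\nabla G_v|\le C|\nabla v||\nabla^2v|$, and $\Phi(v)$ is a tuple of test functions. The usual chain rules hold for $\nabla$, $\nabla^2$ and $\Delta$, and
$\mathbf{Rc}_{\Phi(v)}=D\Phi\,\mathbf{Rc}_v\,D\Phi^T$.
\end{thm}

\begin{thm}[\cite{CM}]\label{iso}
For every $\epsilon>0$ there is $\delta(\epsilon,n)>0$ such that, if $X$ is a noncollapsed $\RCD(-\delta,n)$ space and $\m(B_1(p))\ge(1-\delta)\omega_n$, then
$$n\omega_n^{1/n}\|f\|_{L^{n/(n-1)}}\le(1+\epsilon)\int|\nabla f|\,d\m$$
for all Lipschitz $f$ supported in $B_\delta(p)$.
\end{thm}

\begin{thm}[Theorem 1.1 in \cite{LT}]\label{max}
Let $g(t)$, $t\in[0,T]$, be a possibly incomplete Ricci flow with $Rc\le A/t$. Let $w$ be smooth, with $w\le A/t$ and $(\partial_t-\Delta)w\le0$. If $B_{g(0)}(x,2)$ is relatively compact and $w(\cdot,0)\le0$ on it, then $w(x,t)\le t$ for $t\le\min\{T,T_1(n,A)\}$.
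\end{thm}

\begin{thm}[Theorem 2 in \cite{FIKLN}]\label{whitney}
Let $Y$ be a subset of a Euclidean space and let $\epsilon<c(n)$. Suppose that for each $z\in Y$ the set $Y\cap B_{10}(z)$ is $\epsilon$-close in Hausdorff distance to a flat $n$-disc of radius $10$ centered at $z$. Then $Y$ is $5\epsilon$-close to a smooth, properly embedded $n$-manifold $M$. The nearest point projection $\pi$ is smooth on the $3$-neighborhood of $M$, with $|D^j\pi|\le C_j\epsilon$ for $j\ge2$.
\end{thm}

The local and global theorems will both be reduced to the following setting.
\begin{itemize}
\item[(S1)] $X$ is a noncollapsed $\RCD(-\delta,n)$ space with $\Scal\ge\sigma\ge-n\delta$ on $B_{200}(p)$. For $x\in B_{1/\delta}(p)$ and $r\le1/\delta$, the ball $B_r(x)$ is $\delta r$-GH close to a Euclidean ball, and its volume ratio is within $\delta$ of $1$.
\item[(S2)] $M$ is a smooth $n$-dimensional submanifold of a Euclidean space, and $\varphi:B_{2/\delta}(p)\to M$ has test functions as components. For $x\in B_{200}(p)$ let $u_x$ be the orthogonal projection of $\varphi-\varphi(x)$ to $T_{\varphi(x)}M\cong\R^n$. On $B_{1/\delta}(x)$ we have $|\Delta u_x|\le\delta$, and $u_x$ is $\delta$-close to a pointed $\delta$-GH approximation followed by a $C$-bi-Lipschitz linear map.
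\item[(S3)] The essential oscillation of $\Delta u_x$ on $B_s(x)$ is at most $C_Xs$ for $s\le1$. Here $C_X$ may depend on all the data, but not on $x$ or $s$.
\end{itemize}

The next lemma is a form of the transformation theorem of \cite{CJN,BNS}. We include the proof because $u_x$ need not be harmonic.

\begin{lem}\label{transform}
Assume (S1) and (S2) with $\delta$ small. For $x\in B_{200}(p)$ and $r\le1$ put
$$A_{x,r}=\Big(\fint_{B_r(x)}G_{u_x}\,d\m\Big)^{-1/2},\qquad y_{x,r}=r^{-1}A_{x,r}u_x .$$
Then $|A_{x,r}|\le Cr^{-\Psi}$ and $|A_{x,r}^{-1}|\le C$. On the ball $B_{1000}(x)$ of $(X,d/r)$, the map $y=y_{x,r}$ is a $\Psi$-GH approximation with $|\nabla y|\le C$ and $\int|G_y-I|\,d\m\le\Psi$.
\end{lem}

\begin{proof}
Write $A_r=A_{x,r}$ and $\omega(r)=\fint_{B_{2r}(x)}|A_rG_{u_x}A_r-I|$. By (S2) and (F2), $|\nabla u_x|\le C$ on $B_2(x)$, and $\omega\le\Psi$ on each fixed compact subinterval of $(0,1]$.

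Fix a small $\kappa>0$ and suppose that $\omega\le\kappa$ on $[r,1]$. Then $A_sA_{2s}^{-1}$ is $C\kappa$-close to an orthogonal matrix for $s\in[r,1]$. Hence $|A_r|\le Cr^{-C\kappa}$, and in the rescaled space
$$|\Delta y|\le C\delta,\qquad \fint_{B_s(x)}|\nabla y|^2\le Cs^{C\kappa}\quad(1\le s\le1/r).$$
If $\delta\to0$ and $r\to0$, then $y$ subconverges to a harmonic map on $\R^n$ whose gradient grows sublinearly. This map is linear, and it is orthogonal by the choice of $A_r$. If $r$ stays away from $0$, the same conclusion follows from (S2). In both cases $\omega(r)\to0$. So for small $\delta$ the continuous function $\omega$ never reaches $\kappa$, and the convergence just described proves the lemma.
\end{proof}

Taking $r=\min\{1,d(x,x')\}$ shows that $\varphi$ is injective on $B_{150}(p)$. By invariance of domain it is an open embedding. We identify $B_{150}(p)$ with its image, which gives this ball a smooth structure.

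\section{The construction of the approximating metrics}

In the following theorem $o(1)$ refers to $N\to\infty$.

\begin{thm}\label{smooth}
Assume (S1)--(S3) with $\delta$ small. There are smooth metrics $\tilde g_N$ on $B_{80}(p)$ such that:
\begin{enumerate}
\item $R(\tilde g_N)\ge\sigma-o(1)$ uniformly;
\item $\Area(\partial\Omega)^n\ge(1-\Psi)n^n\omega_n\Vol(\Omega)^{n-1}$ for regular domains $\Omega\subset B_{70}(p)$;
\item $|d_{\tilde g_N}-d|\le\Psi d+o(1)$ on $B_{35}(p)$, and $\tilde g_N$-balls of radius $s\le1$ centered there have volume at most $Cs^n$;
\item $\limsup\Vol_{\tilde g_N}(Y)\le\m(Y)$ for Borel sets $Y$;
\item every $1$-Lipschitz $f$ supported in $B_3(p)$ is a uniform limit of smooth functions $f_N$ supported in $B_4(p)$, with $|df_N|_{\tilde g_N}\le C$ and
$\int(|df_N|_{\tilde g_N}-1)_+^2\,d\Vol_{\tilde g_N}\to0$.
\end{enumerate}
If $X$ is compact, $\varphi:X\to M$ is a homeomorphism, and (S1)--(S3) hold for every $p$, then the $\tilde g_N$ can be defined on all of $M$, with these properties for every $p$.
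\end{thm}

We first describe the argument. At each point and scale we choose a quadratic change of coordinates that minimizes an excess $e$. We mollify the inverse metric in these coordinates and patch the results. Bochner's formula shows that the scalar curvature is at least $\sigma$ plus a nonnegative term, up to an error of order $e^{1+a}/r^2$ with $a>0$. A Campanato-type decay estimate bounds this error by a small multiple of the nonnegative terms at larger scales, with geometrically decreasing weights. A sum of conformal corrections then moves positive curvature to the places where it is needed.

Put $a=2/(n+2)$. The parameters are chosen in the order $\theta$, $\Lambda$, $\delta$, $r_*$. The first two will be dimensional, while $r_*$ may depend on all the data. Below, all centers lie in $B_{130}(p)$ and all scales satisfy $r\le r_*$.

\subsection*{The curvature measure}
In smooth coordinates $v$ on $M$ we decompose
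\begin{equation}\label{split}
\mathbf{Rc}_v=b_v\m+\nu_v,\qquad \nu_v\ge0,\qquad -C_\sigma G_v\le b_v\le C_\sigma G_v,
\end{equation}
with $\tr(G_v^{-1}b_v)=\sigma$ where $\det G_v>0$. To do so, let $Z\ge0$ be the density of $\mathbf{Rc}_v+\delta G_v\m$, and put
$$b_v=-\delta G_v+(\sigma+n\delta)Z/\tr(G_v^{-1}Z).$$
The last term is omitted if $\det G_v=0$ or $\sigma=-n\delta$. The assumption $\Scal\ge\sigma$ gives $\nu_v\ge0$. By Theorem \ref{calculus}, $b$ and $\nu$ transform as tensors. So a smooth metric $g$, with Christoffel symbols $\Gamma$, defines a measure independent of coordinates:
$$\mu_g=g_{ij}\nu_v^{ij}+|\nabla^2v+\Gamma_{ij}\,dv^i\otimes dv^j|_g^2\,\m .$$
Here $g$ contracts the target index, and the other indices are contracted on $X$. For the flat metric of the coordinates we write $\mu_v=\tr\nu_v+|\nabla^2v|^2\m$. On a set where $|\nabla v|\le C$, $|g-I|\le\frac12$ and $|\partial g|\le s$, we have
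\begin{equation}\label{mu}
\mu_g\le C\mu_v+Cs^2\m,\qquad \mu_v\le C\mu_g+Cs^2\m .
\end{equation}

\subsection*{Charts and their excess}
When discussing a chart at $(x,r)$ we work in $(X,d/r)$, with its Hausdorff measure, and write $B_s=B_s(x)$. In this space $\sigma$ becomes $\sigma r^2$. By Lemma \ref{transform} and (S3), for small $r_*$ the map $y=y_{x,r}$ satisfies
\begin{equation}\label{small}
|\Delta y|^2+\osc\Delta y+|b_y|+|\sigma|r^2\le r^{2-a/2}\quad\text{on }B_{1000}.
\end{equation}
For $x'\in B_{10}$ we have $y_{x',r}=\Phi(y)$ on $B_{100}$, where
\begin{equation}\label{transition}
|D\Phi|\le C,\qquad|D^2\Phi|\le r^{2-a/2},\qquad|D^3\Phi|\le r^{5/2}.
\end{equation}
Indeed, write $M$ as a graph over $T_{\varphi(x)}M$. The projection of the normal space at $\varphi(x)$ to $T_{\varphi(x')}M$ has norm at most $C_Xr$. Thus $|D^j\Phi|\le C_Xr^{j-\Psi}$ for $j=2,3$. The bound on $D\Phi$ follows because both Gram matrices are close to $I$ on average.

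A \emph{chart at $(x,r)$} is a map $v=Q(y_{x,r})$, where $Q:\R^n\to\R^n$ is a polynomial of degree at most two with $Q(0)=0$. For a constant $\Lambda\ge1$, define
$$h=G_v-I,\qquad\gamma=|D^2Q|,\qquad e(v)=\int_{B_{100}}|h|\,d\m+\Lambda\gamma^2+r^{2-a}.$$
Call $v$ \emph{good} if $e(v)$ is less than a small dimensional constant. Then $DQ$ is close to an orthogonal matrix. Hence, on $B_{500}$, the map $v$ is a smooth coordinate system and a $\frac1{100}$-GH approximation, and $|h|\le C$.

Let $v_{x,r}$ minimize the excess, and put
$$e(x,r)=e(v_{x,r}),\qquad\bar e(x,r)=\sup_{d(x,x')<20r}e(x',r).$$
Comparison with $Q=\mathrm{id}$ gives $\bar e\le\Psi$. The constants in the next three lemmas do not depend on $\Lambda$.

\begin{lem}\label{basic}
A good chart with excess $e$ satisfies
$$\mu_v(B_{50})\le Ce,\qquad\int_{B_{40}}\big(|h|^2+|\Delta v|^2\big)\,d\m\le Ce^{1+a}.$$
\end{lem}

\begin{proof}
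We have $\Delta v=DQ\,\Delta y+Q_{ij}G_y^{ij}$, and $G_y$ is constant up to $O(\gamma+|h|)$. By \eqref{small}, $\Delta v$ is therefore constant up to $O(e+|h|)$ on $B_{100}$. Let $w$ be a smooth function of $v$ supported in $\{|v|<90\}$, with partial derivatives $w_i,w_{ij}$. By (F3),
$$\int w\,\Delta v^i\,d\m=-\int w_j(G_v^{ij}-J\delta^{ij})\,d\m .$$
For a fixed bump function the right side is $O(e)$. So the constant is $O(e)$, and $|\Delta v|\le C(e+|h|)$.

Tracing \eqref{ric} and integrating by parts gives
\begin{equation}\label{bochner}
\int w\,d\mu_v+\int w\tr b_v\,d\m
=\int\Big(\tfrac12\Delta w\,\tr h+w|\Delta v|^2+w_jG_v^{ij}\Delta v^i\Big)d\m .
\end{equation}
Taking a cutoff for $w$ proves $\mu_v(B_{50})\le Ce$. In particular $\int_{B_{50}}(|\nabla h|^2+|h|^2)\le Ce$. The Nash inequality now gives
$$\|h\|_{L^2(B_{40})}^{2+4/n}\le C\|h\|_{W^{1,2}(B_{50})}^2\|h\|_{L^1(B_{50})}^{4/n}\le Ce^{1+4/n},$$
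and $(1+4/n)/(1+2/n)=1+a$.
\end{proof}

Fix a smooth radial mollifier $\eta\ge0$ of integral one, supported in the unit ball and positive on $\{|z|\le3/4\}$. For a good chart and $|z|<30$ put
$$k_v(z)=\int_{B_{100}}\eta(z-v)\,h\,d\m,\qquad g_v=(I+k_v)^{-1}.$$
We regard $g_v$ as a metric written in the coordinates $v$. Clearly $\|k_v\|_{C^3}\le Ce(v)$.

\begin{lem}\label{model}
$R(g_v)(0)\ge\sigma r^2+c\,\mu_v(B_{1/2})-Ce(v)^{1+a}$.
\end{lem}

\begin{proof}
Use \eqref{bochner} with $w=\eta(v)$, and write $\approx$ for equality up to $O(e^{1+a})$. We have $\Delta w=w_{ii}+O(|h|+|\Delta v|)$ and $J=1+\frac12\tr h+O(|h|^2)$. Also $\int w_{ii}J\,d\m=0$ by (F3). Lemma \ref{basic} gives
\begin{align*}
\int\big(\tfrac12\Delta w\tr h+w|\Delta v|^2\big)&\approx\tfrac12\int w_{ii}\tr h,\\
\int w_jG_v^{ij}\Delta v^i\approx\int w_i\Delta v^i
&=-\int w_{ij}h^{ij}+\int w_{ii}(J-1)\\
&\approx-\int w_{ij}h^{ij}+\tfrac12\int w_{ii}\tr h .
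\end{align*}
The sum is $\approx(\partial_i\partial_i\tr k_v-\partial_i\partial_jk_v^{ij})(0)$, which equals $R(g_v)(0)+O(e^2)$. On the left of \eqref{bochner}, $\tr b_v=\sigma r^2+O(e|h|)$ and $\int w\,d\m=1+O(e)$. The claim follows.
\end{proof}

Different charts give the same mollified metric up to a superlinear error. This is the reason for using quadratic polynomials.

\begin{lem}\label{agree}
Let $v,v'$ be good charts at $(x,r),(x',r)$ with $d(x,x')<10r$, and put $e=e(v)+e(v')$. In the coordinates $v$,
$$\|g_{v'}-g_v\|_{C^2(B_5)}\le Ce^{1+a}.$$
\end{lem}

\begin{proof}
Write $v'=\Theta(v)$ on $\{|v|<20\}$, so that $\Theta=Q'\circ\Phi\circ Q^{-1}$. By \eqref{transition}, $|D^2\Theta|\le C\sqrt e$ and $|D^3\Theta|\le Ce$. Hence
$$D\Theta D\Theta^T-I=h'-D\Theta\,h\,D\Theta^T$$
is affine up to $O(e)$. Its $L^1(dz)$ norm is $O(e)$ by (F3), so its value and first derivatives at $0$ are $O(e)$. Thus $D\Theta(0)$ is within $Ce$ of an orthogonal matrix. Since $\partial_j\partial_l\Theta$ is symmetric in $j,l$, the usual permutation of indices gives $|D^2\Theta(0)|\le Ce$.

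Composing $v'$ with a Euclidean motion does not change $g_{v'}$. We may therefore assume $\Theta=\mathrm{id}+\zeta$ with $\|\zeta\|_{C^3}\le Ce$. Differentiating $\zeta\circ Q=Q'\circ\Phi-Q$ three times gives the better bound
\begin{equation}\label{third}
|D^3\zeta|\le C(e^{3/2}+r^{5/2})\le Ce^{1+a}.
\end{equation}

Put $S=2\sym D\zeta$. Then $h'=h+S(v)+O(e|h|+e^2)$. By (F3), $k_{v'}=k_v+\eta*S+O(e^2)$ in $C^2$. After pulling back by $\Theta$ we obtain
$$g_{v'}^{-1}=I+k_v+(\eta*S-S)+O(e^2)\quad\text{in }C^2.$$
Convolution with $\eta$ fixes affine functions, so $\|\eta*S-S\|_{C^2}\le C\sup|D^2S|$. Now apply \eqref{third}.
\end{proof}

\begin{lem}\label{decay}
For each $\theta\in(0,10^{-4})$ one can choose $\Lambda$, and then $\delta$ and $r_*$ small, so that
$$e(x,\theta r)\le C\theta^{2-a}e(x,r)+C_\theta\,\mu_{v_{x,r}}(B_{1/8}).$$
\end{lem}

\begin{proof}
Let $v=v_{x,r}$ and $e=e(v)$. Replace $y$ by $DQ(0)y$, so that $v=y+q(y)$ with $q$ homogeneous quadratic. Since $DQ(0)$ is $\Psi$-close to an orthogonal matrix, the estimates for $y$ persist up to constants. Put
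$$Z=\mu_v(B_{1/8})+\gamma^2+r^{2-a/2}\le Ce,$$
$$h_0=G_y-I+2\sym Dq(y)=h+O(\gamma|h|+\gamma^2).$$
Let $\bar c$ be the mean of $\Delta y$ on $B_1$. Then
$$\langle\nabla\Delta y^i,\nabla y^j\rangle=\operatorname{div}\big((\Delta y^i-\bar c^i)\nabla y^j\big)-(\Delta y^i-\bar c^i)\Delta y^j .$$
Also $|\nabla^2y|\le C(|\nabla^2v|+\gamma)$, and $|\nu_y|\le C\tr\nu_v$ because $\nu\ge0$. So \eqref{ric}, \eqref{split} and \eqref{small} show that, on $B_{1/8}$, $\Delta h_0$ is the sum of a measure of total variation at most $CZ$ and the divergence of a field bounded by $CZ$.

Let $H$ be harmonic with $h_0-H\in W_0^{1,2}(B_{1/8})$. For $|f|\le1$, the solution $\xi\in W_0^{1,2}(B_{1/8})$ of $-\Delta\xi=f$ has $\|\xi\|_\infty+\|\nabla\xi\|_2\le C$. Testing against uniformly bounded, compactly supported Lipschitz approximations of $\xi$ gives
$$\|h_0-H\|_{L^1(B_{1/8})}\le CZ,\qquad\text{hence}\qquad\|H\|_{L^1(B_{1/8})}\le Ce .$$
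As $\delta\to0$, the functions $H/e$ subconverge to Euclidean harmonic functions and $y$ subconverges to an isometry. For small $\delta$ there is thus an affine function $L=L_0+L_ly^l$, with values in symmetric matrices and coefficients $O(e)$, such that $|H-L|\le C\theta^2e$ on $B_{100\theta}$. Define
$$\zeta^i=-\tfrac12L_0^{ij}y^j-\tfrac14(L^{ij}_l+L^{il}_j-L^{jl}_i)y^jy^l .$$
Then $2\sym D\zeta=-L$, and $v'=v+\zeta(y)$ satisfies
$$G_{v'}-I=h_0-L+O(\gamma^2+\sqrt e\,|h|+e^{3/2}).$$
The map $v'/\theta$ is a chart at $(x,\theta r)$, and $A_{x,r}A_{x,\theta r}^{-1}$ is $\Psi$-close to an orthogonal matrix. Therefore
$$e(x,\theta r)\le C\theta^2e+C_\theta(Z+e^{3/2})+C\Lambda\theta^2(\gamma^2+e^2)+(\theta r)^{2-a},$$
where $C_\theta$ is independent of $\Lambda$. Choose $\Lambda=\theta^{-2}C_\theta$, so that $C_\theta\gamma^2\le\theta^2e$. The terms containing $e^{3/2}$, $e^2$ and $r^{2-a/2}$ are at most $\theta^2e$ when $\delta$ and $r_*$ are small.
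\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Balls now refer to the original distance $d$.

\emph{Step 1: patching.} Take a maximal $r$-separated set $\{x_i\}$ in $B_{120}(p)$, or in $X$ in the compact case, and put $v_i=v_{x_i,r}$. Fix a cutoff $\chi$ on $\R^n$, equal to $1$ on $\{|z|\le2\}$ and supported in $\{|z|<3\}$. On $B_{110}(p)$, or on $X$, define
$$\chi_i=\frac{\chi(v_i)}{\sum_j\chi(v_j)},\qquad g^r=r^2\sum_i\chi_i\,g_{v_i}.$$
The cover has bounded multiplicity and its transition maps are bounded in $C^3$. Let $x'\in B_{10r}(x)$ and let $v$ be any good chart at $(x',r)$. Lemma \ref{agree} gives, in the coordinates $v$ on $B_{5r}(x')$,
\begin{equation}\label{patch}
\|r^{-2}g^r-g_v\|_{C^2}\le C\big(e(v)+\bar e(x,r)\big)^{1+a}.
\end{equation}

Thus $r^{-2}g^r$ is $\Psi$-close to the Euclidean metric in each minimizing chart, and these charts are $\Psi$-GH approximations. Subdividing curves gives $|d_{g^r}-d|\le\Psi(d+r)$ away from the boundary. By (F3), the volume measure $V$ of $g^r$ satisfies
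\begin{equation}\label{volume}
V\le C\m,\qquad\fint_{B_r(x)}\Big|\frac{dV}{d\m}-1\Big|\,d\m\le C\bar e(x,r).
\end{equation}
So $g^r$-balls of radius $s\le1$ have volume comparable to $s^n$.

These balls also satisfy a weak Poincar\'e inequality with dimensional constants. For $s\le r$ this is clear from the charts. For $s>r$ we discretize, as in \cite{CS}. Given a smooth $f$, let $f_i$ be its $V$-mean on $B_r(x_i)$ and put $\bar f=\sum f_i\chi_i$. The Poincar\'e inequality at scale $r$ gives
$$\sup_{B_r(x_i)}|\nabla\bar f|_X^2+r^{-2}\fint_{B_r(x_i)}|f-\bar f|^2dV\le C\fint_{B_{Cr}(x_i)}|df|_{g^r}^2\,dV .$$
Now apply the Poincar\'e inequality of $X$ to $\bar f$ and use $V\le C\m$.

\emph{Step 2: inequalities between scales.} Let $r_k=\theta^k$ and $g_k=g^{r_k}$ for $k\ge k_0$, where $r_{k_0}\le r_*$. Fix a continuous cutoff $\xi$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Define
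$$D_k(x)=r_k^{-2}\bar e(x,r_k)^{1+a},\qquad P_k(x)=r_k^{-n}\int\xi\big(d(x,\cdot)/r_k\big)\,d\mu_{g_k}.$$
We claim that
\begin{align}
R(g_k)&\ge\sigma+cP_k-CD_k,\qquad P_k\le Cr_k^{-2}\bar e(\cdot,r_k),\label{one}\\
D_{k+1}&\le C\theta^{a-a^2}D_k+\Psi P_k,\label{two}\\
P_k(x)&\le Cr_k^{-n}\mu_{g_{k+1}}(B_{r_k}(x))+C_\theta D_k(x).\label{three}
\end{align}
Rescaling both metrics to unit scale multiplies $\mu_{g_k}$ by $r_k^{2-n}$. So \eqref{one} follows from Lemmas \ref{basic} and \ref{model}, together with \eqref{patch} and \eqref{mu}.

For \eqref{two}, write $\bar e=\bar e(x,r_k)$ and let $x'\in B_{20r_{k+1}}(x)$. Let $E$ be the mass appearing in Lemma \ref{decay} at $(x',r_k)$. Then $E\le\Psi$, and $E\le Cr_k^2P_k(x)+C\bar e^2$ by \eqref{mu}. Hence
$$e(x',r_{k+1})^{1+a}\le C\theta^{2+a-a^2}\bar e^{1+a}+\Psi\big(r_k^2P_k(x)+\bar e^2\big).$$
Take the supremum over $x'$ and divide by $r_{k+1}^2$.

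For \eqref{three}, let $x'\in B_{r_k/2}(x)$ and $v=v_{x',r_k}$. Then $v/\theta$ is a chart at $(x',r_{k+1})$ with excess at most $C_\theta\bar e$. For the same reason $\bar e(x',r_{k+1})\le C_\theta\bar e$. By \eqref{patch}, both $r_k^{-2}g_k$ and $r_k^{-2}g_{k+1}$ equal $I+O(C_\theta\bar e)$ in $C^1$ near $x'$, in the coordinates $v$. Since $C_\theta\bar e\le\Psi$, \eqref{mu} gives
$$\mu_{g_k}\le C\mu_{g_{k+1}}+C_\theta r_k^{-2}\bar e^2\m\quad\text{on }B_{r_k/2}(x),$$
and \eqref{three} follows. Note that its first constant is independent of $\theta$.

\emph{Step 3: the conformal corrections.} Fix $N>k_0$. From now on $\Delta$ and $V$ belong to $g_N$. Choose a smooth domain $W$ with $B_{90}(p)\subset W\subset B_{100}(p)$, or take $W=M$ in the compact case. The functions $P_k$ are continuous, so there are smooth $\tilde P_k$ with $P_k\le\tilde P_k\le P_k+1/N$. For $k_0\le k<N$ solve
$$(r_k^{-2}-\Delta)\psi_k=\tilde P_{k+1}\ \text{ in }W,\qquad\psi_k=0\ \text{ on }\partial W .$$
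The maximum principle and \eqref{one} give $0\le\psi_k\le\Psi$.

By Step 1 and the heat kernel lower bound under doubling and Poincar\'e inequalities \cite[Chapter 5]{SC}, the Dirichlet heat kernel of $W$ is at least $cr_k^{-n}$ for $x\in B_{80}(p)$, $d(x,x')\le2r_k$ and $t\in[r_k^2,2r_k^2]$. Integrating in $t$ and using Fubini's theorem, we get
$$r_k^{-2}\psi_k(x)\ge cr_k^{-n}\int_{B_{2r_k}(x)}P_{k+1}\,dV\ge cr_k^{-n}\mu_{g_{k+1}}(B_{r_k}(x)).$$
So on $B_{80}(p)$ inequality \eqref{three} becomes
\begin{equation}\label{four}
P_k\le C_1r_k^{-2}\psi_k+C_\theta D_k,\qquad C_1=C_1(n)\ge1 .
\end{equation}

Put $\lambda=1/(4C_1)$, and fix $\theta$ so that the coefficient of $D_k$ in \eqref{two} is at most $\lambda/2$. With sums over $k_0\le k<N$, let
$$\psi=\sum\lambda^{N-k}\psi_k,\qquad\mathcal S=\sum\lambda^{N-k}r_k^{-2}\psi_k,$$
$$\mathcal P=\sum\lambda^{N-k}P_k,\qquad\mathcal D=D_N+\sum\lambda^{N-k}D_k .$$
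Summing \eqref{two} and \eqref{four} gives
$$\mathcal D\le\lambda^{N-k_0}D_{k_0}+\tfrac12\mathcal D+\Psi\mathcal P,\qquad\mathcal P\le C_1\mathcal S+C_\theta\mathcal D .$$
For small $\delta$ it follows that $\mathcal P\le2C_1\mathcal S+o(1)$ and $D_N\le\Psi\mathcal S+o(1)$. Consequently
$$\Delta\psi\ge\mathcal S-\lambda(\mathcal P+P_N)-o(1)\ge\tfrac12\mathcal S-P_N-o(1).$$

Let $a_n=4(n-1)/(n-2)$ and $s=c/(2a_n)$, with $c$ from \eqref{one}. Define
$$U=1-s\psi\in[1-\Psi,1],\qquad\tilde g_N=U^{4/(n-2)}g_N .$$
Then
\begin{align*}
U^{\frac{n+2}{n-2}}R(\tilde g_N)&=a_ns\Delta\psi+R(g_N)U\\
&\ge\tfrac c4\mathcal S-\tfrac c2P_N+\sigma U+\tfrac c2P_N-CD_N-o(1)\\
&\ge\sigma U+\tfrac c8\mathcal S-o(1).
\end{align*}
Finally $|\sigma||U-U^{\frac{n+2}{n-2}}|\le C|\sigma|\psi\le C|\sigma|r_*^2\mathcal S\le\frac c8\mathcal S$ for small $r_*$. This proves (1). Assertion (3) follows from Step 1.

\emph{Step 4: the isoperimetric inequality.} It suffices to prove (2) for $g_N$. Write $r=r_N$, $n'=n/(n-1)$, $I_n=n\omega_n^{1/n}$, $\mathsf V=\Vol(\Omega)$ and $\mathsf A=\Area(\partial\Omega)$. We may assume $\mathsf A\le I_n\mathsf V^{1/n'}$. Fix a small $\tau>0$. Applying the Euclidean Sobolev inequality to each $\chi_i1_\Omega$ and summing gives
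$$I_n\mathsf V^{1/n'}\le(1+\Psi)(\mathsf A+C\mathsf V/r).$$
If $\mathsf V\le(\tau r)^n$, this gives $\mathsf A\ge(1-\Psi-C\tau)I_n\mathsf V^{1/n'}$.

Otherwise $r\mathsf A\le C\mathsf V/\tau$. Let $f_i$ be the mollification of $1_\Omega$ at radius $\tau^2$ in the coordinates $v_i$, and put $f=\sum\chi_if_i$. Since $df=\sum\chi_i\,df_i+\sum(f_i-1_\Omega)\,d\chi_i$, the Euclidean estimates for mollification give
$$\int|f-1_\Omega|\,dV\le C\tau^2r\mathsf A\le C\tau\mathsf V,\qquad\int|df|\,dV\le(1+\Psi+C\tau^2)\mathsf A .$$
On $B_r(x_i)$ we also have
$$f\le C_\tau r^{-n}\Vol(\Omega\cap B_{Cr}(x_i)),\qquad|df|\le C_\tau r^{-n}\Area(\partial\Omega\cap B_{Cr}(x_i)).$$
The second bound uses $\sum d\chi_j=0$ and the Poincar\'e inequality in the charts. Moreover $|\nabla f|_X\le(1+\Psi+C|G_{v_i}-I|)|df|$ on this ball. Summing over $i$ and using \eqref{volume}, we find
$$\int f^{n'}d\m\ge(1-C\tau-C_\tau\Psi)\mathsf V,\qquad\int|\nabla f|_X\,d\m\le(1+C\tau+C_\tau\Psi)\mathsf A .$$
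Apply Theorem \ref{iso}, after rescaling. Choosing first $\tau$ and then $\delta$ small proves (2).

\emph{Step 5: convergence.} Let $\epsilon_k(x)$ be the supremum of $e(y_{x',r_k})$ over $x'\in B_{20r_k}(x)$. The Poincar\'e inequality and Lemma \ref{transform} give, for large $k$,
\begin{equation}\label{ae}
\bar e(x,r_k)\le\epsilon_k(x)\le r_k^{1/2}\fint_{B_{Cr_k}(x)}(1+|\nabla^2\varphi|)\,d\m .
\end{equation}
The right side tends to $0$ in $L^1$ and almost everywhere. By \eqref{volume}, $dV/d\m\to1$ in $L^1$. Since $U\le1$, this proves (4). Also $\int\psi_k\,dV\le r_k^2\int\tilde P_{k+1}\,dV$. By \eqref{one} and \eqref{ae}, the right side tends to $0$ as $k\to\infty$, uniformly in $N$. Hence $\int(1-U)\,dV\to0$.

For (5), use the partition at scale $r_N$ and put
$$f_N=\sum_i\chi_i\,\big(\eta*(f\circ v_i^{-1})\big)\circ v_i .$$
Then $|f_N-f|\le Cr_N$ and $|df_N|\le C$. Let $x$ be a point where (F4) holds and $\epsilon_N(x)\to0$. After rescaling by $r_N$, the charts near $x$ subconverge to Euclidean isometries. In each chart the rescaled $f-f(x)$ converges uniformly to an affine function of slope at most one, and its mollification converges in $C^1$ to the same function. Since $\sum d\chi_i=0$, we get $\limsup|df_N|_{g_N}(x)\le1$. Now (5) follows from dominated convergence, $V\le C\m$ and the convergence of $U$.
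\end{proof}

\section{The proof of the local existence theorem}

We now flow the metrics $\tilde g_N$ and pass to a limit. Scalar curvature and entropy bounds do not control distances \cite{LNN}, and Theorem \ref{smooth}(3) recovers $d$ only up to a factor $1+\Psi$. So the initial distance of the limit must be identified separately. We use the heat equation for one inequality. For the other we use a volume argument in the spirit of Burago--Ivanov \cite{BI}.

\begin{proof}[Proof of Theorem \ref{local}]
We may assume that $\alpha$ is smaller than a dimensional constant and that $\sigma\ge-n\delta$. Multiply the distance by a large fixed factor. By Bishop--Gromov and (F1), conditions (S1)--(S3) then hold with $M=\R^n$, a harmonic map $\varphi$, and a new $\delta$ as small as we wish.

\emph{Step 1: the limit flow.} Apply Theorem \ref{cheng} to $\tilde g_N$ with $r_0=30$. For large $N$ we get flows $\tilde g_N(t)$ on $B_{14}(p)\times[0,T]$ satisfying \eqref{bounds}. Here $T=T(n,\alpha)$, and we decrease it when necessary. Since $(\partial_t-\Delta)R\ge0$, Theorem \ref{max} gives on $B_{11}(p)$
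\begin{equation}\label{scalar}
R\ge-2\ \text{ for }t\le T,\qquad R\ge\sigma-o(1)-t\ \text{ for }t\le T_\sigma,
\end{equation}
where $T_\sigma>0$ is independent of $N$.

Let $d_t^N$ be the distance of $\tilde g_N(t)$. By the distance estimate of Hamilton and Perelman \cite[Lemma 8.3]{P},
\begin{equation}\label{shrink}
d_s^N(x,x')+C\sqrt s\le d_t^N(x,x')+C\sqrt t\qquad(s\le t)
\end{equation}
whenever $x\in B_5(p)$ and $d_t^N(x,x')\le6$. We also have
\begin{equation}\label{expand}
d_t^N\le C(d_0^N+\sqrt t)\quad\text{on }B_2(p).
\end{equation}
This follows from a standard packing argument. It suffices to treat a $\tilde g_N$-geodesic of length at most $\sqrt t$. Choose a maximal disjoint family of $\tilde g_N(t)$-balls of radius $\sqrt t$ centered on it. By \eqref{bounds} and \eqref{scalar}, each has $\tilde g_N$-volume at least $ct^{n/2}$. By \eqref{shrink}, they all lie in one $\tilde g_N$-ball of radius $C\sqrt t$. So there are at most $C$ of them, and the doubled balls cover the geodesic.

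By the local form of Hamilton's compactness theorem \cite{H2}, the flows on $B_{\tilde g_N(T)}(p,1)$ subconverge smoothly to a flow $(M',g(t))$, $t\in(0,T]$. Choose $\rho$ and $T$ small. By \eqref{shrink} and \eqref{expand}, all minimizing $\tilde g_N(t)$-geodesics between points of $B_{3\rho}(p)$ then stay in $B_{\tilde g_N(T)}(p,\frac12)$. The convergence gives maps $\iota_N:B_{3\rho}(p)\to M'$.

Since $\alpha$ is small, $d_T^N\le(T/t)^{1/4}d_t^N$. Taking $t=s^2$ in \eqref{expand} shows that $d_T^N(x,x')\le Cs^{1/2}+o(1)$ whenever $d(x,x')\le s\le\sqrt T$. So $\iota_N$ subconverges uniformly to a continuous map $\iota$. The functions $d_t(x,x')=d_{g(t)}(\iota x,\iota x')=\lim d_t^N(x,x')$ satisfy
$$\tfrac12d-C\sqrt t\le d_t\le Cd+C\sqrt t .$$
Thus $\iota$ is injective, and hence an open embedding. By this estimate and \eqref{shrink}, $d_t$ converges uniformly as $t\to0$ to a distance $d'\le Cd$. The bounds \eqref{bounds} and \eqref{scalar} pass to the limit. It remains to prove $d'=d$ on $B_\rho(p)$.

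\emph{Step 2: $d\le d'$.} Fix $x\in B_{3\rho}(p)$ and apply Theorem \ref{smooth}(5) to $f=(2-d(x,\cdot))_+$. On a smooth domain between $B_{13}(p)$ and $B_{14}(p)$, solve $(\partial_t-\Delta_{\tilde g_N(t)})w=0$ with initial value $f_N$ and zero boundary values. Then $|w|\le C$, and interior estimates give $|\nabla w|^2\le C/t$ on $B_{12}(p)$. Along the Ricci flow,
$$(\partial_t-\Delta)|\nabla w|^2=-2|\nabla^2w|^2 .$$
So Theorem \ref{max} gives $|\nabla w|\le C$ on $B_9(p)$. Interior estimates at scale $\sqrt t$ then give $|\Delta w|\le C/\sqrt t$ on $B_8(p)$. Hence $|w(\cdot,t)-f_N|\le C\sqrt t$ there.

The function $Z=(|\nabla w|-1)_+$ is a bounded subsolution of the heat equation on $B_8(p)$. For $0\le j\le n+2$, let $E_j(t)$ be the integral of $Z^2$ at time $t$ over
$$\{d_t^N(p,\cdot)+C\sqrt t\le5-j/(n+2)\}.$$
If $\chi$ is a nonincreasing cutoff function of $d_t^N(p,\cdot)+C\sqrt t$ that vanishes beyond $5$, then $\partial_t\chi\le0$ by \eqref{shrink}. Together with \eqref{scalar} this gives
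$$\frac d{dt}\int Z^2\chi^2\le2\int Z^2(|\nabla\chi|^2+\chi^2).$$
Therefore $E_{j+1}(t)\le o(1)+C\int_0^tE_j$. Since $E_0\le C$, we get $E_{n+2}(t)\le o(1)+Ct^{n+2}$.

For fixed $t$, the mean value inequality at scale $\sqrt t$ now gives $|\nabla w|\le1+Ct+o(1)$ on $B_{\tilde g_N(t)}(p,1)$. Letting $N\to\infty$, we obtain for $x'\in B_{3\rho}(p)$
$$d(x,x')=f(x)-f(x')\le(1+Ct)d_t(x,x')+C\sqrt t .$$
Letting $t\to0$ proves $d\le d'$.

\emph{Step 3: $d'\le d$.} Fix $x_0\in B_\rho(p)$. The function $f=d'(x_0,\cdot)$ is Lipschitz on $B_{3\rho}(p)$. Let $x$ be a point where (F4) holds for $f$ and where $\epsilon_k(x)\to0$, as in \eqref{ae}. Put $s=|\nabla f|(x)$. After passing to a subsequence and rotating, the charts $y_{x,r_k}$ converge to Euclidean coordinates in which the blow-up of $f$ is $sy^1$.

The set $Y_k=y_{x,r_k}^{-1}([0,1]^n)$ is a smooth cube with $\m(Y_k)/r_k^n\to1$. By Besicovitch's inequality \cite[Section 5.6]{BBI}, the product of the $d_t^N$-distances between its opposite faces is at most
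$$\Vol_{\tilde g_N(t)}(Y_k)\le e^{2t}\Vol_{\tilde g_N}(Y_k).$$
Let $N\to\infty$ and then $t\to0$. By Theorem \ref{smooth}(4), the product of the $d'$-distances between opposite faces is at most $\m(Y_k)$.

Now divide each distance by $r_k$ and let $k\to\infty$. The lower limit for the first pair of faces is at least $s$, because $f$ is $1$-Lipschitz for $d'$. For the other pairs it is at least $1$, by Step 2. Hence $s\le1$. So $|\nabla f|\le1$ almost everywhere, and $f$ is locally $1$-Lipschitz. Geodesics between points of $B_\rho(p)$ stay in $B_{3\rho}(p)$, and therefore $d'\le d$ on $B_\rho(p)$. Scaling back completes the proof.
\end{proof}

\section{The applications to compact spaces}

On a compact space, transitions between harmonic coordinates need not be smooth. The next lemma supplies the map $\varphi$ by solving a damped harmonic map equation.

\begin{lem}\label{base}
For every $\delta>0$ there is $\delta'(n,\delta)>0$ such that the following holds. If $X$ is compact and satisfies (S1) with $\delta'$ at every point, then there is a homeomorphism $\varphi$ from $X$ onto a closed submanifold $M$ of a Euclidean space for which (S2) and (S3) hold with $\delta$ at every point.
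\end{lem}

\begin{proof}
Take a large number $\ell$ and a maximal $\ell/100$-separated set $\{p_i\}$. Let $\xi$ be smooth and nonincreasing, with $\xi(s)=1-s$ for $s\le\frac12$ and $\xi(s)=0$ for $s\ge1$. Put
$$F_0=\big(\ell\,\xi(d(p_i,\cdot)^2/\ell^2)\big)_i .$$
At most $C$ components are nonzero on any ball of radius $\ell$, so $F_0$ is $C$-Lipschitz. The same formula on $\R^n$ gives a smooth map with
$$|D^2F_0|\le C/\ell,\qquad|F_0(x)-F_0(x')|\ge c\min\{d(x,x'),\ell\}.$$
For the lower bound, use a point $p_i$ near $x$ if $d(x,x')\ge\ell/10$. Otherwise use one near the point at distance $\ell/4$ from $x$ in the direction of $x'$.

Let $\delta'\to0$ and let $\ell\to\infty$ sufficiently slowly. In this proof $o(1)$ refers to that limit. The lower bound then holds on $X$ up to $o(1)$. On each ball of fixed radius, $F_0$ is $o(1)$-close to a GH approximation followed by a $C$-bi-Lipschitz affine embedding. Theorem \ref{whitney} gives a closed manifold $M$ that is $o(1)$-close to $F_0(X)$, with $|D^2\pi|+|D^3\pi|=o(1)$.

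The heat flow of $X$ satisfies $|\nabla e^{t\Delta}f|\le Ct^{-1/2}e^{\delta't}\|f\|_\infty$. So $(1-\Delta)^{-1}$ maps $L^\infty$ to the bounded Lipschitz functions with norm at most $C$. Testing against unit vectors gives the same bound for vector-valued maps. The map $F_1=(1-\Delta)^{-1}F_0$ is $C$-Lipschitz by the Bakry--\'Emery estimate. Also $F_1-F_0=o(1)$, because the heat kernels converge to the Euclidean one with uniform Gaussian bounds, and the Euclidean heat flow fixes affine maps.

For $\|F-F_1\|_\infty+\operatorname{Lip}(F-F_1)\le1$ define
$$\mathcal N(F)=-\big(D\pi_F|_{T_{\pi(F)}M}\big)^{-1}\big[D^2\pi_F(\nabla F,\nabla F)\big]^\top,$$
where $\top$ denotes the part tangent to $M$ at $\pi(F)$. As a map into $L^\infty$, $\mathcal N$ has size and Lipschitz constant $o(1)$. The contraction principle gives a solution of $F=F_1-(1-\Delta)^{-1}\mathcal N(F)$. Thus
$$\Delta F=F-F_0+\mathcal N(F),\qquad F-F_0=o(1).$$
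Since $F$ is Lipschitz and $\Delta F\in L^2$, the Gram matrix of $F$ lies in $W^{1,2}$ \cite{G}. So $\Delta F\in W^{1,2}$, and the components of $\varphi=\pi\circ F$ are test functions. By the choice of $\mathcal N$,
$$\Delta\varphi=D\pi_F(F-F_0)+\big[D^2\pi_F(\nabla F,\nabla F)\big]^\perp=o(1).$$
The first term is Lipschitz. At a point $x'$ the second is bounded and normal to $M$ at $\varphi(x')$, so its projection to $T_{\varphi(x)}M$ is $O(d(x,x'))$. This proves (S3).

Condition (S2) follows from $\varphi-F_0=o(1)$ and the smallness of the second fundamental form of $M$. If $\varphi(x)=\varphi(x')$, then $d(x,x')=o(1)$, and so $x=x'$ by Lemma \ref{transform}. Hence $\varphi$ is a homeomorphism onto a component of $M$, which we rename $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
By Bishop--Gromov and compactness, all sufficiently small balls have volume ratio at least $1-2\delta$. After rescaling, (F1) and Lemma \ref{base} put us in the compact case of Theorem \ref{smooth}. Theorem \ref{cheng} gives flows $\tilde g_N(t)$ on $M$ for a time independent of $N$. They satisfy \eqref{bounds}, and $R\ge\sigma-o(1)$ by the maximum principle.

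The estimates \eqref{shrink} and \eqref{expand} now hold globally. As in Section 4, we obtain a limit flow on a closed connected manifold $M'$ and an open embedding $\iota:X\to M'$, which must be onto. The distances $d_t$ converge uniformly to a length metric $d'$ that is bi-Lipschitz to $d$. Steps 2 and 3 of Section 4 show that $d'=d$ near every point. Since both are length metrics, they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
Apply Theorem \ref{global} with $\sigma=0$ and $\alpha=\frac12$. By the strong maximum principle for $(\partial_t-\Delta)R=2|Rc|^2$, either some $g(t)$ has positive scalar curvature or $Rc\equiv0$. In the second case the flow is constant, so $\iota$ is an isometry onto a smooth Ricci-flat manifold.

A smooth manifold homeomorphic to a torus is spin and enlargeable, so it has no metric of positive scalar curvature \cite{GL}. A Ricci-flat metric on it is a flat torus by Bochner's theorem. This proves (1). The spin condition is homotopy invariant, and $\hat A$ is a topological invariant by Novikov's theorem. So (2) follows from Lichnerowicz's vanishing theorem.

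In (3), such a space would be $\RCD(0,n)$, hence smooth and Ricci-flat by (2). Its sectional curvature is nonnegative, so it would be flat. Then $\hat A=0$, a contradiction.
\end{proof}

\end{document}
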